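\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sln}{\mathfrak{sl}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\git}{/\!\!/}
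\newcommand{\hkq}{/\!\!/\!\!/}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Implosion and the Kaledin--Lehn--Sorger conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14L24, 14E15, 53D20, 53C26}

\begin{abstract}
Kaledin, Lehn and Sorger conjectured that a representation $V$ of a
semisimple group $G$ has smooth quotient $V\git G$ whenever the
symplectic reduction of $T^*V$ has a symplectic resolution. We prove
this for all stable representations, and show by a quiver example that
it is false in general. For a stable action of an arbitrary reductive
group, the correct conclusion is that $V\git G$ has a small resolution.
\end{abstract}

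\maketitle

\section*{Introduction}

Kaledin \cite{Ka1} and Verbitsky \cite{Ve} found a link between
symplectic resolutions and classical invariant theory. If a finite
group $G$ acts on a vector space $V$ and $(V\oplus V^*)/G$ has a
symplectic resolution, then $G$ acts on $V$ as a reflection group, so
that $V/G$ is smooth. For a complex reductive group the place of
$(V\oplus V^*)/G$ is taken by the symplectic reduction
\[
  T^*V\hkq G=\mu^{-1}(0)\git G,
\]
where $\mu$ is the moment map. Kaledin, Lehn and Sorger proposed the
following extension (see \cite{Be,Te}; we use the formulation of
\cite[Conjecture~1.5]{FL2}).

\begin{conjecture}
Let $V$ be a finite-dimensional representation of a semisimple group
$G$. If $T^*V\hkq G$ has a symplectic resolution, then $V\git G$ is
smooth.
\end{conjecture}

Throughout, the reduction carries its reduced structure and resolutions
are projective. If the reduction is reducible, the hypothesis is that
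each component has a symplectic resolution.

Becker \cite{Be} and Terpereau \cite{Te} examined the question for
particular representations of classical groups. The most general result
we know concerns representations that are $2$-large in the sense of
Schwarz. For these the conjecture follows from the work of Bellamy and
Schedler \cite{BS}, and Fu and Liu \cite{FL2} have recently proved a
non-linear analogue. The reduction of a $2$-large representation of a
semisimple group is $\mathbb Q$-factorial and terminal, so it has no
symplectic resolution unless it is smooth already. This method
therefore does not reach any case in which a non-trivial resolution
exists.

In this paper we settle the conjecture. It is true for every
\emph{stable} representation, that is, whenever the general orbit is
closed. More generally it is true if the general fibre of
$V\to V\git G$ has finitely many orbits, or if $\mu^{-1}(0)$ is
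irreducible (Corollary~\ref{cor:KLS}). Without any such hypothesis it
is false: there are counterexamples for $\SL(2)\times\SL(3)$, the
first of dimension $15$ (Theorem~\ref{thm:counter}).

The two answers fit together as follows. The reduction always contains
a canonical closed subvariety birational to the cotangent bundle of the
smooth locus of $V\git G$. We call it the principal part. For any
reductive group acting on any smooth affine variety $V$, we show that a
symplectic resolution of the principal part forces $V\git G$ to have a
small resolution, and to be smooth if it is $\mathbb Q$-factorial
(Theorem~\ref{thm:main}). In the stable case the principal part is a
component of the reduction. In our counterexamples it has codimension
two.

The method comes from the hyperk\"ahler implosion of Dancer, Kirwan and
Swann \cite{DKS}. They reduce a space of quivers by special linear
groups and obtain a single space whose torus reductions at varying
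levels are the Kostant varieties. By a codimension argument they
identify this space with the affine completion of a cotangent bundle.
They then observe that the affine completion of the base is the fixed
set of the scaling action, so that it is smooth if the implosion is.

We start from a symplectic resolution $Y$ and realise it as the torus
reduction at level zero of a larger symplectic variety. The reduction
at level one is smooth and affine. This step is an equivariant form of
Kaledin's twistor deformation \cite{Ka2,Ka3}, and the use of
deformations to obstruct resolutions goes back to Ginzburg and Kaledin
\cite{GK}. The new observation is that, when $V\git G$ is factorial,
the affine completion of $T^*(V\git G)_\reg$ is an \emph{open subset}
of the reduction at level one. The scaling action is lost on moving
away from level zero, but it reappears on this open subset, and the
fixed point argument of \cite{DKS} applies there.

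The paper is arranged as follows. In \S\ref{sec:red} we define the
principal part, and in \S\ref{sec:aff} we isolate the argument that we
take from implosion. Section~\ref{sec:graded} studies the scaling
action on a resolution, and \S\ref{sec:torus} constructs the family of
torus reductions. The positive results are proved in
\S\ref{sec:quot}. The counterexamples, which are again reductions of
quivers by special linear groups, are given in \S\ref{sec:quiver}.

\section{Symplectic reductions}
\label{sec:red}

We work over $\C$. A \emph{symplectic resolution} of an irreducible
Poisson variety is a projective birational Poisson morphism to it from
a smooth irreducible symplectic variety.

Let $G$ be a reductive group, not necessarily connected, acting on a
smooth irreducible affine variety $V$. We write
\[
  q\colon V\to Z=V\git G,\qquad X=T^*V\hkq G .
\]
The variety $Z$ is normal. The Poisson algebra $\cO(T^*V)^G$ is graded
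by degree along the cotangent fibres, and its bracket has degree $-1$.
The coordinate rings of $X$ and of its components are quotients of this
algebra by homogeneous Poisson ideals.

As $G$ is reductive, an element $f\in\cO(T^*V)^G$ of degree $k$ is the
symbol of an invariant differential operator of order $k$. This
operator preserves $\cO(Z)$, so it induces an operator of order at most
$k$ on the smooth locus $Z_\reg$. Let $\rho(f)$ be the $k$th symbol of
the latter. Taking $k$-fold commutators with functions on $Z$ gives
\begin{equation}
  \label{eq:rho}
  \rho(f)(z,\eta)=f(v,dq_v^*\eta)
  \qquad (z=q(v)\in Z_\reg,\ \eta\in T_z^*Z).
\end{equation}
We obtain a homomorphism of graded Poisson algebras
\[
  \rho\colon\cO(T^*V)^G\to\cO(T^*Z_\reg).
\]
It factors through $\cO(X)$, because $\mu(v,dq_v^*\eta)=0$.

\begin{definition}
The \emph{principal part} of $X$ is the irreducible closed Poisson
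subvariety $X_\pr=\Spec(\im\rho)$.
\end{definition}

For $h\in\cO(Z)$, a subscript $h$ will denote the open set where
$h\ne0$.

\begin{lemma}
\label{lem:principal}
There is a non-zero $h\in\cO(Z)$ such that $Z_h$ is smooth and $\rho$
identifies $(X_\pr)_h$ with $T^*Z_h$. If the general fibre of $q$ has
finitely many orbits, then $X_\pr$ is an irreducible component of $X$.
\end{lemma}

\begin{proof}
By generic smoothness we may choose $h$ so that $Z_h$ and
$q\colon V_h\to Z_h$ are smooth. As $V_h$ is affine and $G$ is
reductive, the inclusion $q^*T^*Z_h\subset T^*V_h$ has an equivariant
splitting. A point of $T^*V_h$ is then a triple $(v,\xi,\eta)$, where
$\xi$ is a covector at $v$ on the fibre $V_z=q^{-1}(z)$ through $v$,
and $\eta\in T^*_zZ$. A function of $(z,\eta)$ defines an invariant
function on $T^*V_h$, which $\rho$ sends back to the original function.
This proves the first statement.

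For the second, choose $h$ so that every fibre over $Z_h$ also has
finitely many orbits. We claim that $X_h=(X_\pr)_h$, which will suffice.
Suppose that $f\in\cO(T^*V_h)^G$ has $\rho(f)=0$, and write
$f=\sum f_j$ with $f_j$ homogeneous of degree $j$ in $\xi$. Each $f_j$
is invariant, and $f_0=0$ by \eqref{eq:rho}.

Fix $(z,\eta)$. Then $f_j$ becomes an invariant function on $T^*V_z$,
and $\mu$ becomes the moment map of $T^*V_z$. The zero set of this
moment map is the union of the conormal bundles of the finitely many
orbits, so its components are conical and Lagrangian. The Hamiltonian
flow of $f_j$ preserves the moment map, and hence is tangent to each
component. Since the components are Lagrangian, $f_j$ is constant on
each of them, and for $j>0$ the constant is zero by homogeneity. Thus
$f$ vanishes on $\mu^{-1}(0)_h$, as claimed.
\end{proof}

\begin{remark}
\label{rem:stable}
For a stable action the general fibre of $q$ is a single orbit, since a
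closed orbit of maximal dimension cannot lie in the closure of another
orbit. By a theorem of Popov \cite{Po}, a representation of a connected
semisimple group is stable if and only if its generic stabiliser is
reductive. This covers every representation with finite generic
stabiliser, and in particular every $2$-large representation.
\end{remark}

\section{Affine completions}
\label{sec:aff}

In the situation of \cite{DKS}, $V$ is the space of diagrams
$\C\to\C^2\to\dots\to\C^n$ and $G=\prod_{i<n}\SL(i)$. Let $N$ be a
maximal unipotent subgroup of $\SL(n)$ and put $S=\SL(n)/N$. It is
shown in \cite[\S4, \S7]{DKS} that $Z$ and $X$ are the affine
completions $\Spec\cO(S)$ and $\Spec\cO(T^*S)$, and that smoothness of
the second implies smoothness of the first. We shall use that argument
in the following form.

\begin{lemma}
\label{lem:completion}
Let $E$ be a vector bundle over an irreducible variety $S$. Suppose
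that the total space of $E$ is isomorphic to an open subset of a smooth
affine variety $M$. Then $\cO(S)$ is finitely generated and
$\Spec\cO(S)$ is smooth.
\end{lemma}

\begin{proof}
We may take $M$ to be irreducible. Remove from $M$ those components of
$M\setminus E$ that have codimension one. They form a Cartier divisor,
so what remains is a smooth affine variety $M'$. The complement of $E$
in $M'$ has codimension at least two, whence $\cO(M')=\cO(E)$.

This algebra is non-negatively graded by degree along the fibres of
$E$, and its degree zero part is $\cO(S)$. The grading defines an action
of $\C^*$ on $M'$ with fixed point scheme $\Spec\cO(S)$. The fixed point
scheme of a torus acting on a smooth variety is smooth \cite{Iv}.
\end{proof}

It is important that no action of $\C^*$ on $M$ is assumed.

\section{Graded resolutions}
\label{sec:graded}

From here until Theorem~\ref{thm:graded} we fix the following data. Let
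$A=\bigoplus_{k\geqslant0}A_k$ be a finitely generated normal graded
domain with a Poisson bracket of degree $-1$. Put $W=\Spec A$ and
$Z=\Spec A_0$, and assume that
\begin{equation}
  \label{eq:dim}
  \dim W=2d,\qquad \dim Z=d.
\end{equation}
Let $\pi\colon Y\to W$ be a symplectic resolution, with symplectic form
$\omega$. In our application $W$ will be the normalisation of $X_\pr$.

The grading defines the \emph{scaling action} of $\C^*$ on $W$, with
$f(aw)=a^kf(w)$ for $f\in A_k$. We say that such an $f$ has
\emph{weight} $k$. The fixed set is $Z$, and the projection $W\to Z$
sends $w$ to $\lim_{a\to0}aw$.

Note that $A_0$ is integrally closed in $\C(W)$. Indeed, an element
integral over $A_0$ lies in $A$, and by inspection of its top
homogeneous component it has weight zero. Hence $Z$ is normal and
$\C(Z)$ is algebraically closed in $\C(W)$.

The next lemma is well known (cf.\ \cite{Ka1,Nam}).

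\begin{lemma}
\label{lem:lift}
The scaling action lifts to $Y$, and $a^*\omega=a\omega$.
\end{lemma}

\begin{proof}
The formula holds wherever the lift is defined, as the bracket has
degree $-1$. Consider the birational map $\sigma(a,y)=(a,ay)$ of
$\C^*\times Y$. Since $\pi$ is proper, $\sigma$ and $\sigma^{-1}$ are
defined outside sets of codimension two. They multiply the volume form
$da\wedge\omega^d$ by units, so they are open immersions where defined.
Thus $\sigma$ is an isomorphism in codimension one. The same reasoning
applies to each individual $a$, so the abstract group $\C^*$ acts on
$\Pic Y$.

Let $L$ be ample on $Y$ and let $p\colon\C^*\times Y\to Y$ be the
projection. We have $\sigma^*p^*L\cong p^*L'$ for some $L'\in\Pic Y$,
and therefore $a^*L\cong L'$ for all but finitely many $a$. Every
element of $\C^*$ is a ratio of two such $a$, and so fixes the class of
$L$. It follows that $L'\cong L$. Now $\sigma$ induces an automorphism
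of the section ring of $p^*L$, whose $\Proj$ is $\C^*\times Y$. Hence
$\sigma$ is regular.
\end{proof}

We shall use the theorem of Bia\l ynicki-Birula \cite{BB} in the
following form. Let $\C^*$ act on a smooth quasi-projective variety and
let $F$ be a component of the fixed set. The points whose limit as
$a\to0$ exists and lies in $F$ form a locally closed subvariety, the
\emph{attracting set} of $F$. It is an equivariant Zariski locally
trivial bundle over $F$, with fibre the positive weight part of the
tangent space at a point of $F$.

\begin{lemma}
\label{lem:F}
The fixed set in $Y$ has a component $F$ along which the tangent
weights are $0$ and $1$, each with multiplicity $d$. The restriction
$\pi\colon F\to Z$ is projective and birational.
\end{lemma}

\begin{proof}
As $\pi$ is proper, every point of $Y$ has a limit. So some fixed
component $F$ has open attracting set $F^+$, and the tangent weights
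along $F$ are non-negative. The form $\omega$ pairs weight $k$ with
weight $1-k$, which gives the first statement. In particular
$\dim F=d$.

The composite $F^+\to F\to Z$ agrees with $Y\to W\to Z$, so it is
dominant and we have $\C(Z)\subset\C(F)\subset\C(W)$. The first
extension is algebraic by \eqref{eq:dim}, and is therefore trivial.
\end{proof}

Choose an ample line bundle $L$ on $Y$. Replacing it by a power, we may
assume that it is linearised for the scaling action and that
\[
  R=\bigoplus_{m\geqslant0}R_m,\qquad R_m=H^0(Y,L^m),
\]
is generated by $R_1$ over $R_0=A$. Each $R_m$ is a finite $A$-module,
so its weights are bounded below. As $W$ is affine and $Y$ has trivial
canonical bundle, the relative Kawamata--Viehweg vanishing theorem gives
\begin{equation}
  \label{eq:vanish}
  H^i(Y,L^m)=0\qquad(i>0,\ m\geqslant0).
\end{equation}

\section{Torus reductions}
\label{sec:torus}

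We now build a symplectic variety $P$, with a Hamiltonian action of a
one-dimensional torus $T$, whose reduction at level zero is $Y$.
Formally along $Y$ this is the twistor deformation of Kaledin
\cite{Ka2}, who also showed that its generic fibre is affine
\cite{Ka3}. For actions contracting $W$ to a point, algebraic versions
are given in \cite{GK,Nam}. We need equivariance for an action with
fixed set $Z$, so we carry out the construction in full.

For an affine open set $U\subset Y$ put
\[
  B(U)=\cO(U)[[t]][z,z^{-1}].
\]
We extend the bracket of $\cO(U)$ to $B(U)$, continuously in $t$, by
declaring that $t$ and $z$ commute with $\cO(U)$ and that $\{t,z\}=z$.

\begin{lemma}
\label{lem:local}
For each unit $g\in\cO(U)[[t]]$ there is a unique Poisson automorphism
$\phi_g$ of $B(U)$ such that
\[
  \phi_g(t)=t,\qquad\phi_g(z)=gz,\qquad
  \phi_g(f)\in f+t\,\cO(U)[[t]]\quad(f\in\cO(U)).
\]
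These automorphisms form a group $\Gamma$. Let $\Gamma_n$ be the normal
subgroup acting trivially modulo $t^n$. Then
$\Gamma/\Gamma_1\cong\cO(U)^\times$, and for $n\geqslant1$ the map
$c\mapsto\phi_{1+t^nc}$ identifies $\cO(U)$ with
$\Gamma_n/\Gamma_{n+1}$, which is central in $\Gamma/\Gamma_{n+1}$.
\end{lemma}

\begin{proof}
An element $b\in\cO(U)[[t]]$ commutes with $gz$ if and only if
\begin{equation}
  \label{eq:ode}
  \partial b/\partial t=g^{-1}\{g,b\}.
\end{equation}
This equation has a unique solution with given constant term. So the
centraliser of $gz$ in $\cO(U)[[t]]$ is a Poisson subalgebra projecting
isomorphically onto $\cO(U)$, and $\phi_g(f)$ must be the lift of $f$
to this subalgebra. The subalgebra commutes with $t$, and
$\{t,gz\}=gz$, so the resulting homomorphism $\phi_g$ is Poisson. It is
bijective because on $\cO(U)[[t]]$ it is the identity modulo $t$.

Uniqueness gives $\phi_g\phi_h=\phi_{g\phi_g(h)}$, from which we see
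that $\Gamma$ is a group. If $g\equiv1+t^nc$ modulo $t^{n+1}$, then by
\eqref{eq:ode} $\phi_g$ is the identity on $\cO(U)[[t]]$ modulo
$t^{n+1}$. So, modulo $t^{n+1}$, it multiplies elements of degree $m$ in
$z$ by $1+mt^nc$. This operation commutes with all of $\Gamma$ modulo
$t^{n+1}$, and the remaining statements follow.
\end{proof}

\begin{proposition}
\label{prop:R}
There is a finitely generated Poisson domain
$\cR=\bigoplus_{m\geqslant0}\cR_m$, with a second grading by weight, and
a non-zero element $t\in\cR_0$ of weight one, such that
\begin{enumerate}
\item $\cR/t\cR=R$ as bigraded algebras;
\item $\cR$ is generated by $\cR_1$ over $\cR_0$, and the weights of
  $\cR_0$ are non-negative;
\item $\{\cR_m,\cR_{m'}\}\subset\cR_{m+m'}$, the bracket has weight
  $-1$, and $\{t,s\}=ms$ for $s\in\cR_m$;
\item the induced bracket on $\Proj\cR$ restricts on $Y=\{t=0\}$ to the
  given one.
\end{enumerate}
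\end{proposition}

\begin{proof}
Choose finitely many non-zero generators $e_i$ of the $A$-module $R_1$,
with $e_i$ of weight $k_i$. The sets $U_i=\{e_i\ne0\}$ form a cover of
$Y$ by invariant affine open sets. Write $z_i$ for the variable $z$ in
$B(U_i)$, and give $t$ and $z_i$ the weights $1$ and $k_i$. A series is
said to have weight $k$ if all its terms do.

We look for units $g_{ij}\in\cO(U_i\cap U_j)[[t]]$ of weight $k_j-k_i$,
with constant term $e_j/e_i$, such that the maps
$\phi_{ij}=\phi_{g_{ij}}$ satisfy
\begin{equation}
  \label{eq:cocycle}
  \phi_{ij}\phi_{jl}=\phi_{il}.
\end{equation}
Here we regard $\phi_{ij}$ as sending $z_j$ to $g_{ij}z_i$. It preserves
weights, since both sides of \eqref{eq:ode} lower the weight by one.

Taking $g_{ij}=e_j/e_i$ solves \eqref{eq:cocycle} modulo $\Gamma_1$.
Suppose that it is solved modulo $\Gamma_n$. By Lemma~\ref{lem:local},
the classes of $\phi_{ij}\phi_{jl}\phi_{il}^{-1}$ in
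$\Gamma_n/\Gamma_{n+1}$ form a \v Cech $2$-cocycle for $\cO_Y$ of weight
$-n$. The \v Cech complex is graded by weight, so by \eqref{eq:vanish}
this cocycle is the coboundary of a cochain $(c_{ij})$ of weight $-n$.
Multiplying $g_{ij}$ by $1-t^nc_{ij}$ gives a solution modulo
$\Gamma_{n+1}$. In the limit we obtain \eqref{eq:cocycle}.

Let $\cR_{m,k}$ be the space of families $(b_i)$, where
$b_i\in\cO(U_i)[[t]]z_i^m$ has weight $k$ and $b_i=\phi_{ij}(b_j)$ on
overlaps. Put $\cR_m=\bigoplus_k\cR_{m,k}$. Then $\cR$ embeds as a
Poisson subalgebra of each $B(U_i)$. In particular it is a domain
satisfying (iii).

Setting $t=0$ and $z_i=e_i$ defines a homomorphism $\cR\to R$ with
kernel $t\cR$. It is surjective, because the obstructions to lifting a
homogeneous section order by order in $t$ lie in $H^1(Y,L^m)=0$. This
gives (i), and (iv) can be read off in $B(U_i)$.

A non-zero homogeneous element of $\cR_m$ is a power of $t$ times an
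element with non-zero image in $R_m$. So the weights of $\cR_m$ have the
same lower bound as those of $R_m$. Induction on the weight now shows
that $\cR$ is generated by $t$ together with bihomogeneous lifts of
generators of $R$. This proves (ii) and finite generation.
\end{proof}

Let $T\cong\C^*$ be the torus corresponding to the grading by $m$. Put
\[
  P=\Spec\cR\setminus\{\cR_1=0\},\qquad \cY=\Proj\cR .
\]
Then $P\to\cY$ is a principal $T$-bundle. The line bundle $\cL=\cO(1)$
on $\cY$ is ample and restricts to $L$ on $Y$, and local sections of
$\cL^m$ are functions of degree $m$ on $P$. The weights define scaling
actions on $P$ and $\cY$. We write $Y_1$ for the fibre of
$t\colon\cY\to\C$ over $1$.

\begin{proposition}
\label{prop:affine}
The morphism $t\colon\cY\to\C$ is smooth, and $P$ is a smooth symplectic
variety on which $T$ acts with moment map $t$. The reduction $Y_1$ at
level one is a smooth affine variety.
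\end{proposition}

\begin{proof}
The morphism $t$ is flat with zero fibre $Y$, so it is smooth along $Y$.
At a point of $P$ where $t=0$, take as local coordinates $t$, a
non-vanishing $s\in\cR_1$, and lifts $y_1,\dots,y_{2d}$ to $\cY$ of local
coordinates on $Y$. We have $\{t,y_i\}=0$ and $\{t,s\}=s$, while the
matrix $(\{y_i,y_j\})$ is invertible. So the Poisson structure is
non-degenerate at this point.

The set of points of $\cY$ at which $t$ is not smooth, or over which the
Poisson structure degenerates, is therefore a closed set missing $Y$,
and it is invariant under scaling. But $\cY$ is projective over
$\Spec\cR_0$ and the weights of $\cR_0$ are non-negative. Hence every
point of $\cY$ has a limit as $a\to0$, and this limit lies in $Y$. So
the set is empty.

Let $\Omega$ be the symplectic form on $P$. Let $\zeta$ and $\epsilon$
be the vector fields generating the action of $T$ and the scaling
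action. Proposition~\ref{prop:R}(iii) says that $\zeta=\{t,\cdot\}$, so
$t$ is the moment map. The one-form $\Theta=\Omega(\epsilon,\cdot)$ is
$T$-invariant, and
\[
  \Theta(\zeta)=\pm\,\epsilon(t)=\pm\,t .
\]
Up to sign, then, $\Theta$ restricts to an algebraic connection on the
principal bundle over $Y_1$. It follows that $\cL$ has degree zero on
every complete curve in $Y_1$. As $\cL$ is ample there are no such
curves. The projective morphism $Y_1\to\Spec\cR_0$ is therefore finite,
and $Y_1$ is affine.
\end{proof}

\section{The structure of the quotient}
\label{sec:quot}

We next look for vector bundles inside $Y_1$. Let $F$ be the fixed
component of Lemma~\ref{lem:F}.

\begin{proposition}
\label{prop:S}
Let $S\subset F$ be a non-empty open set on which some positive power of
$L$ is trivial. Then $\cO(S)$ is finitely generated and $\Spec\cO(S)$ is
smooth.
\end{proposition}

\begin{proof}
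All the fixed points of the scaling action on $\cY$ lie in $Y$, so $F$
is also a fixed component of $\cY$. As $t$ is smooth and has weight one,
the tangent weights of $\cY$ along $F$ are $0$ and $1$, with
multiplicities $d$ and $d+1$. The attracting set $\cU$ of $F$ is
therefore open in $\cY$, and it is a bundle over $F$ whose fibre is
$\C^{d+1}$ with the scalar action. The transition maps commute with
scalars, so they are linear and $\cU$ is a vector bundle. The function
$t$ has weight one and $dt\ne0$, so $t$ is a non-zero linear form on
each fibre.

Let $\cU_S$ be the restriction of this bundle to $S$, and let
$E\subset\cU_S$ be the kernel of $t$. Then $\cU_S\cap Y_1$ is an open
subset of $Y_1$, and it is an affine bundle over $S$ modelled on $E$. We
claim that it has a section.

Suppose that $L^m$ is trivial on $S$. Restriction to the zero section
is an isomorphism $\Pic\cU_S\to\Pic S$, so $\cL^m$ has a nowhere
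vanishing section $s$ over $\cU_S$. View $s$ as a function of degree $m$
on the corresponding open subset of $P$. The derivation
\[
  f\mapsto\frac{\{f,s\}}{ms}
\]
preserves $T$-invariant functions and sends $t$ to $1$. So it is a
vector field on $\cU_S$ on which $dt$ takes the value $1$. Along the
zero section the tangent bundle of $\cU_S$ is $TS\oplus\cU_S$, and $dt$
vanishes on $TS$. The second component of our vector field is thus a
section of $\cU_S$ with $t=1$, which proves the claim.

Hence $E\cong\cU_S\cap Y_1$ is open in the smooth affine variety $Y_1$,
and we may apply Lemma~\ref{lem:completion}.
\end{proof}

\begin{remark}
The bundle $E$ is the normal bundle of $S$ in $Y$, which $\omega$
identifies with $T^*S$. We may think of $\cU\cap Y_1$ as the cotangent
bundle of $F$ twisted by $L$. The hypothesis on $S$ removes the twist.
\end{remark}

A projective birational morphism $Z'\to Z$ of normal varieties is
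\emph{small} if its exceptional set has codimension at least two in
$Z'$.

\begin{theorem}
\label{thm:graded}
Let $W$ and $Z$ be as in \S\ref{sec:graded}, with $W$ admitting a
symplectic resolution. If $Z'\to Z$ is small and $Z'$ is
$\mathbb Q$-factorial, then $Z'$ is smooth. In particular, if $Z$ is
$\mathbb Q$-factorial then it is smooth.
\end{theorem}

\begin{proof}
As $Z$ is normal, $F\to Z$ is an isomorphism over the complement of a
set of codimension at least two. So there is an open set
$Z^\circ\subset Z'$, with complement of codimension at least two, which
is identified with an open subset of $F$. The restriction of $L$ to
$Z^\circ$ comes from a Weil divisor $D$ on $Z'$.

Any point of $Z'$ has an affine neighbourhood $U$ on which a positive
multiple of $D$ is principal. Proposition~\ref{prop:S} then applies to
$S=U\cap Z^\circ$. Since $\cO(S)=\cO(U)$ by normality, $U$ is smooth.
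\end{proof}

We return to the setting of \S\ref{sec:red}.

\begin{theorem}
\label{thm:main}
Let a reductive group $G$ act on a smooth irreducible affine variety
$V$, and suppose that the principal part of $T^*V\hkq G$ has a
symplectic resolution. Then:
\begin{enumerate}
\item $V\git G$ has a small resolution, and so is smooth in codimension
  two;
\item if $V\git G$ is $\mathbb Q$-factorial, it is smooth;
\item if $V$ is a representation and the identity component $G^\circ$ is
  semisimple or trivial, then $\cO(V)^G$ is a polynomial ring.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $A$ be the normalisation of $\cO(X_\pr)$. It is the ring of
functions on the resolution, so it is a Poisson algebra and $\Spec A$
has a symplectic resolution. By Lemma~\ref{lem:principal}, $A$ has
dimension $2\dim Z$ and is a graded Poisson subalgebra of the normal
domain $\cO(T^*Z_\reg)$. As $\cO(Z_\reg)=\cO(Z)$, we have $A_0=\cO(Z)$.
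So Theorem~\ref{thm:graded} applies, and gives (ii).

By \cite{BGLM}, a reductive quotient $Z$ of a smooth affine variety
carries an effective divisor $\Delta$, with rational coefficients, such
that $(Z,\Delta)$ is Kawamata log terminal. By
\cite[Corollary~1.4.3]{BCHM}, such a variety admits a small morphism
$Z'\to Z$ with $Z'$ $\mathbb Q$-factorial. Theorem~\ref{thm:graded}
shows that $Z'$ is smooth, which is (i).

In case (iii) the group $G^\circ$ has no non-trivial characters, so the
irreducible factors of a $G^\circ$-invariant polynomial are invariant.
Thus $V\git G^\circ$ is factorial, and its finite quotient $Z$ is
$\mathbb Q$-factorial. By (ii) $Z$ is smooth. As $\cO(V)^G$ is
positively graded, it is a polynomial ring.
\end{proof}

\begin{corollary}
\label{cor:KLS}
The Kaledin--Lehn--Sorger conjecture holds for a representation $V$ of a
connected semisimple group $G$ in each of the following cases:
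\begin{enumerate}
\item the general fibre of $V\to V\git G$ has finitely many orbits;
\item $V$ is stable, for example if its generic stabiliser is finite;
\item $\mu^{-1}(0)$ is irreducible.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} it is enough to know that $X_\pr$ is a
component of $X$. In cases (i) and (ii) this follows from
Lemma~\ref{lem:principal} and Remark~\ref{rem:stable}.

For (iii), note that every invariant rational function on $V$ is a ratio
of invariant polynomials, as $G$ has no non-trivial characters. The
general orbit therefore has codimension $\dim Z$. So over a dense open
subset of $V$, the set $\mu^{-1}(0)$ consists of the points
$(v,dq_v^*\eta)$. If $\mu^{-1}(0)$ is irreducible these points are dense
in it, and \eqref{eq:rho} gives $X_\pr=X$.
\end{proof}

For finite $G$, Theorem~\ref{thm:main}(iii) is the result of Kaledin and
Verbitsky quoted in the introduction. Theorem~\ref{thm:graded} also
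applies directly to spaces of implosion type.

\begin{corollary}
\label{cor:impl}
Let $S$ be a smooth irreducible quasi-affine variety whose Picard group
is torsion, and suppose that $\cO(T^*S)$ is finitely generated. If
$\Spec\cO(T^*S)$ has a symplectic resolution, then $Z=\Spec\cO(S)$ is
smooth and $\Spec\cO(T^*S)=T^*Z$.
\end{corollary}

\begin{proof}
Take $A=\cO(T^*S)$. As $S$ and $T^*S$ are quasi-affine, \eqref{eq:dim}
holds. The complement of $S$ in $Z$ has codimension at least two, so the
class group of $Z$ is $\Pic S$, and $Z$ is $\mathbb Q$-factorial. Hence
$Z$ is smooth, and then $\cO(T^*S)=\cO(T^*Z)$.
\end{proof}

For the universal implosion the absence of non-trivial symplectic
resolutions was already known from the work of Gannon \cite{Ga}; see
also \cite{FL1} for horospherical spaces.

\section{Quiver diagrams}
\label{sec:quiver}

We finish by showing that the conjecture fails in general. When a quiver
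is reduced by a special linear group, as in \cite[\S5]{DKS}, the moment
map equation at that vertex contains a free scalar. If the space at the
vertex is large enough, however, the scalar is forced to vanish, and the
result is the same as a reduction by a general linear group. The latter
has characters, which we can use to construct a resolution.

Fix $g\geqslant3$ and put
\begin{equation}
  \label{eq:V}
  G=\SL(2)\times\SL(3),\qquad
  V=\sln(2)^{\oplus g}\oplus\Hom(\C^3,\C^2).
\end{equation}
Using trace pairings, a point of $T^*V$ is a diagram
\[
  \C^3\ \underset{\beta}{\overset{\alpha}{\rightleftarrows}}\ \C^2
\]
together with trace-free endomorphisms $A_1,B_1,\dots,A_g,B_g$ of
$\C^2$. Write $\nu(A,B)=\sum_k[A_k,B_k]$. The equation $\mu=0$ says that
\begin{equation}
  \label{eq:mm}
  \beta\alpha=\lambda I_3,\qquad \nu(A,B)+\alpha\beta=\lambda'I_2
\end{equation}
for some scalars $\lambda$ and $\lambda'$.

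Let $C\subset\sln(2)^{\oplus2g}$ be the hypersurface $\det\nu=0$. Let
$C^\circ\subset C$ be the open set where $\nu\ne0$ and the $2g$ matrices
have no common eigenvector.

\begin{lemma}
\label{lem:C}
The hypersurface $C$ is irreducible and normal, and $C^\circ$ is smooth
and dense in it.
\end{lemma}

\begin{proof}
The tuples with a common eigenvector form a closed set of dimension at
most $4g+1$. Any other tuple has finite stabiliser in $\SL(2)$ by
Schur's lemma, so the moment map $\nu$ is a submersion there. It follows
that the scheme $\det\nu=0$ has dimension $6g-1$ and is smooth along
$C^\circ$, and that $C\setminus C^\circ$ has dimension at most
$\max(4g+1,6g-3)=6g-3$. By Serre's criterion $C$ is normal. Being a cone
it is connected, and hence irreducible.
\end{proof}

\begin{theorem}
\label{thm:counter}
For the representation \eqref{eq:V}, the reduction $X=T^*V\hkq G$ is an
irreducible normal variety of dimension $6g-4$ and has a symplectic
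resolution, but $V\git G$ is singular.
\end{theorem}

\begin{proof}
The group $\SL(3)$ has a dense orbit in $\Hom(\C^3,\C^2)$, so
\[
  V\git G=\sln(2)^{\oplus g}\git\SL(2).
\]
This has dimension $3g-3$. There are no linear invariants, so the
invariants $\tr(A_iA_j)$ for $i\leqslant j$ and $\tr(A_iA_jA_k)$ for
$i<j<k$ are independent in the cotangent space at the origin. Their
number is $\binom{g+1}2+\binom g3$, which exceeds $3g-3$ when
$g\geqslant3$. So $V\git G$ is singular.

We next identify $X$. In \eqref{eq:mm} the matrix $\beta\alpha$ has rank
at most two, so $\lambda=0$. Taking traces gives $\lambda'=0$. Thus
$M=\alpha\beta$ satisfies $M^2=0$ and $M=-\nu(A,B)$. Conversely, every
nilpotent $2\times2$ matrix is a product $uw$ of a column and a row with
$wu=0$, and we may pad these with zeros to obtain $\alpha$ and $\beta$.
By the first fundamental theorem, the $\SL(3)$-invariants of two vectors
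and two covectors are generated by the entries of $M$. Hence
$\mu^{-1}(0)\git\SL(3)=C$ and
\[
  X=C\git\SL(2).
\]
By Lemma~\ref{lem:C} this is irreducible and normal. The orbits in
$C^\circ$ are closed and have dimension three. So $\dim X=6g-4$, and
$C^\circ$ is the full preimage in $C$ of a dense open set
$X^\circ\subset X$.

Now let $\GL(2)$ act on $V'=\sln(2)^{\oplus g}\oplus\C^2$. A point of
$T^*V'$ is a tuple $(A,B,u,w)$, with $u$ a column and $w$ a row, and the
moment map is
\[
  \mu'=\nu(A,B)+uw .
\]
Its vanishing implies that $wu=0$. The polynomials in $u$ and $w$ that
are invariant under the centre of $\GL(2)$ are generated by the entries
of $uw$. So we again have $T^*V'\hkq\GL(2)=C\git\SL(2)$. The two Poisson
structures on this variety agree. Indeed $\alpha\beta$ and $uw$ are both
moment maps for $\GL(2)$, so both structures are induced by the same
surjection from the Poisson algebra
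$\cO(T^*\sln(2)^{\oplus g}\times\gl(2)^*)^{\SL(2)}$.

Consider the geometric invariant theory quotient $Y$ of $\mu'^{-1}(0)$
with respect to the determinant character. This is a Nakajima quiver
variety with the traces of the loops removed. With the appropriate sign,
a point is semistable exactly when $u$ generates $\C^2$ under the $A_k$
and $B_k$, and $\GL(2)$ acts freely on such points \cite{Ki,Nak}. So $Y$
is smooth and symplectic, and $Y\to X$ is projective and Poisson.

At a point of $\mu'^{-1}(0)$ lying over $X^\circ$ we have $uw=-\nu\ne0$,
and the $A_k,B_k$ have no common eigenvector. Every such point is
therefore semistable, and $Y\to X$ is an isomorphism over $X^\circ$. The
connected component of $Y$ containing $X^\circ$ is a symplectic
resolution of $X$.
\end{proof}

In this example the principal part has dimension $6g-6$, and by
Theorem~\ref{thm:main} it has no symplectic resolution. The general
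fibre of $V\to V\git G$ consists of finitely many orbits together with
one family, parametrised by the images of the rank one maps $\alpha$. So
Corollary~\ref{cor:KLS}(i) fails as soon as a one-parameter family of
orbits is allowed.

\begin{remark}
As a scheme, $\mu^{-1}(0)\git G$ is not reduced, since $\tr M$ is a
non-zero nilpotent. It is, however, reduced along $X^\circ$. The first
equation of \eqref{eq:mm} gives $3M^2=(\tr M)M$, which by the
Cayley--Hamilton theorem reads $2(\tr M)M=3(\det M)I_2$. Where $M$ is not
scalar this puts $\tr M$ and $\det M$ in the ideal, and we recover the
smooth scheme $C^\circ$. So our resolution is also a projective
birational morphism to the scheme-theoretic reduction.
\end{remark}

Two further examples mark the limits of Theorem~\ref{thm:main}.

\begin{example}
Replace $\SL(3)$ and $\C^3$ in \eqref{eq:V} by a second copy of $\SL(2)$
and $\C^2$. The generic stabiliser is now finite, so the representation
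is stable. Its quotient is the product of the previous one with a line,
and so is singular.

The invariants of $(\alpha,\beta)$ under the new factor are generated by
the entries of $M$ together with $\det\alpha$ and $\det\beta$. The locus
$\det\alpha=\det\beta=0$ in the reduction is therefore the variety
$C\git\SL(2)$ above. If $\alpha$ or $\beta$ is invertible then the moment
map equations give $\nu=0$, so this locus contains a non-empty open set
and is a component. Thus, even for a stable representation, a resolution
of a component other than the principal one does not force smoothness.
\end{example}

\begin{example}
Let $\C^*$ act on $\C^4$ with weights $(1,1,-1,-1)$. The action is
stable, and the reduction is the closure of the minimal nilpotent orbit
of $\sln(4)$, which is resolved by $T^*\mathbb P^3$. The quotient is the
three-dimensional quadric cone. This is singular and has a small
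resolution, so for general reductive groups the conclusion of
Theorem~\ref{thm:main}(i) cannot be strengthened to smoothness.
\end{example}

\begin{thebibliography}{99}

\bibitem{Be} T.~Becker, \emph{On the existence of symplectic resolutions
of symplectic reductions}, Math. Z. \textbf{265} (2010), 343--363.

\bibitem{BS} G.~Bellamy and T.~Schedler, \emph{On symplectic resolutions
and factoriality of Hamiltonian reductions}, Math. Ann. \textbf{375}
(2019), 165--176.

\bibitem{BB} A.~Bia\l ynicki-Birula, \emph{Some theorems on actions of
algebraic groups}, Ann. of Math. (2) \textbf{98} (1973), 480--497.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~D. Hacon and J.~McKernan,
\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem{BGLM} L.~Braun, D.~Greb, K.~Langlois and J.~Moraga,
\emph{Reductive quotients of klt singularities}, Invent. Math.
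\textbf{237} (2024), 1643--1682.

\bibitem{DKS} A.~Dancer, F.~Kirwan and A.~Swann, \emph{Implosion for
hyperk\"ahler manifolds}, Compos. Math. \textbf{149} (2013), 1592--1630.

\bibitem{FL1} B.~Fu and J.~Liu, \emph{The affine closure of cotangent
bundles of horospherical spaces}, arXiv:2502.06383.

\bibitem{FL2} B.~Fu and J.~Liu, \emph{Hamiltonian reductions as affine
closures of cotangent bundles}, arXiv:2601.03068.

\bibitem{Ga} T.~Gannon, \emph{Proof of the Ginzburg--Kazhdan
conjecture}, Adv. Math. \textbf{448} (2024), 109701.

\bibitem{GK} V.~Ginzburg and D.~Kaledin, \emph{Poisson deformations of
symplectic quotient singularities}, Adv. Math. \textbf{186} (2004),
1--57.

\bibitem{Iv} B.~Iversen, \emph{A fixed point formula for action of tori
on algebraic varieties}, Invent. Math. \textbf{16} (1972), 229--236.

\bibitem{Ka1} D.~Kaledin, \emph{On crepant resolutions of symplectic
quotient singularities}, Selecta Math. (N.S.) \textbf{9} (2003),
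529--555.

\bibitem{Ka2} D.~Kaledin, \emph{On the coordinate ring of a projective
Poisson scheme}, Math. Res. Lett. \textbf{13} (2006), 99--107.

\bibitem{Ka3} D.~Kaledin, \emph{Derived equivalences by quantization},
Geom. Funct. Anal. \textbf{17} (2008), 1968--2004.

\bibitem{Ki} A.~D. King, \emph{Moduli of representations of
finite-dimensional algebras}, Quart. J. Math. Oxford (2) \textbf{45}
(1994), 515--530.

\bibitem{Nak} H.~Nakajima, \emph{Quiver varieties and Kac--Moody
algebras}, Duke Math. J. \textbf{91} (1998), 515--560.

\bibitem{Nam} Y.~Namikawa, \emph{Flops and Poisson deformations of
symplectic varieties}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008),
259--314.

\bibitem{Po} V.~L. Popov, \emph{Stability criteria for the action of a
semisimple group on a factorial manifold}, Math. USSR-Izv. \textbf{4}
(1970), 527--535.

\bibitem{Te} R.~Terpereau, \emph{Invariant Hilbert schemes and
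desingularizations of symplectic reductions for classical groups},
Math. Z. \textbf{277} (2014), 339--359.

\bibitem{Ve} M.~Verbitsky, \emph{Holomorphic symplectic geometry and
orbifold singularities}, Asian J. Math. \textbf{4} (2000), 553--563.

\end{thebibliography}

\end{document}
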